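\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\hd}{\dim_{\mathcal H}}

\title{On volume sets with nonempty interior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact set $E\subset\R^d$ of dimension $d-1$ need not determine any simplex of nonzero volume, since it may lie in a hyperplane. We show that this is the only reason why the thresholds in the volume problem grow with $d$. If $E$ is not contained in a hyperplane, then its volume set has positive measure when $\hd(E)>1$ and contains an interval when $\hd(E)>3/2$. When $\hd(E)>2$, an interval is obtained by moving a single vertex, and another vertex may be prescribed arbitrarily. The exponents $1$ and $2$ are optimal. For $k$-simplices, in any set that contains a nondegenerate one, we obtain an interval above dimension $(d-k+3)/2$. This identifies the optimal threshold for arbitrary compact sets whenever $k\ge (d+5)/3$. We also find the optimal exponents in the theorems of Greenleaf, Iosevich and Taylor on strongly pinned volumes and, for $d\ge2$, on dot products of differences.
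\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

Steinhaus \cite{St} proved that the difference set of any set of positive Lebesgue measure is a neighborhood of $0$. For sets of measure zero, the model result of this kind is due to Mattila and Sj\"olin \cite{MS}: the distances determined by a compact $E\subset\R^d$ fill an interval once $\hd(E)>(d+1)/2$. Falconer \cite{F85} had obtained positive measure in the same range, and a proof of his conjecture that $d/2$ suffices for positive measure has recently appeared \cite{OAI}.

Greenleaf, Iosevich and Taylor \cite{GIT21,GIT22,GIT24} carried the Mattila--Sj\"olin theorem over to general configurations, using $L^2$ bounds for Fourier integral operators. The thresholds given by the general theorem of \cite{GIT22} always exceed $d/2$, and that paper closes by asking whether the thresholds in its examples are sharp. We study this question mainly for volumes, where the right exponents turn out to be far below $d/2$.

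For $x^0,\dots,x^k\in\R^d$, put
$$V_k(x^0,\dots,x^k)=\left|(x^1-x^0)\wedge\cdots\wedge(x^k-x^0)\right|,$$
which is $k!$ times the volume of the simplex with these vertices. Let $V_k(E)$ be the set of values of $V_k$ on $E^{k+1}$. Given a tuple $B=(x^0,\dots,x^j)$ with $j<k$, let $V_k^B(E)$ be the set of values obtained by fixing these vertices and letting the others range over $E$. If $j=k-1$, so that only one vertex moves, we call $B$ a \emph{base}.

It was shown in \cite[Thm. 1.2]{GIT22} that $V_d^{x^0}(E)$ has nonempty interior for every $x^0\in\R^d$, provided that $d\ge3$ and
\begin{equation}\label{eqn GIT}
\hd(E)>d-1+\frac1d .
\end{equation}
This improved on \cite{GIM}. Shmerkin and Yavicoli \cite{SY} then used slicing to prove that $V_d(E)$ has positive measure if $\hd(E)>d-1$. Subsets of a hyperplane show that $d-1$ cannot be lowered for arbitrary sets. For $2\le k<d$, Palsson and Psaromiligkos \cite{PP} obtained nonempty interior of $V_k^{x^0}(E)$ when $\hd(E)>(d+k-1)/2$; see \cite{GP,BFIOP} for other recent work on pinned volumes.

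Our first result is that, as soon as $E$ determines one nonzero volume, the ambient dimension plays no role.

\begin{theorem}\label{thm full} (Volumes of full-dimensional simplices)
Let $d\ge2$, and let $E\subset\R^d$ be a compact set not contained in a hyperplane.
\smallskip

(i) One has $\hd(V_d(E))\ge\min(\hd(E),1)$. If $\hd(E)>1$, there is a base $B\in E^d$ for which $V_d^B(E)$ has positive Lebesgue measure.
\smallskip

(ii) If $\hd(E)>3/2$, then $V_d(E)$ has nonempty interior. In fact, so does $V_d^B(E)$ for some $B\in E^{d-1}$.
\smallskip

(iii) If $\hd(E)>2$, there is a base $B\in E^d$ for which $V_d^B(E)$ has nonempty interior.
\smallskip

\noindent The exponents in (i) and (iii) are optimal for every $d$.
\end{theorem}

\begin{remark}
The new cases are $d\ge3$. In the plane, see \cite{OSW,SY} for (i) and \cite{GIT24} for the threshold $3/2$. Part (i) is a continuous counterpart of the theorem of Dumitrescu and T\'oth \cite{DT} on the number of distinct volumes in a finite set. Its second assertion can also be deduced quickly from the Beck-type theorem of Bright, Ortiz and Zakharov \cite{BOZ}.
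\end{remark}

The same phenomenon occurs with a prescribed vertex, which is the setting of \eqref{eqn GIT}.

\begin{theorem}\label{thm pinned} (Strongly pinned volumes)
Let $d\ge3$, $x^0\in\R^d$, and let $E\subset\R^d$ be a compact set not contained in a hyperplane through $x^0$. If $\hd(E)>2$, then there are $x^1,\dots,x^{d-1}\in E$ such that
$$\left\{\,\left|\det\left[x^1-x^0,\dots,x^{d-1}-x^0,\,x-x^0\right]\right| : x\in E\,\right\}$$
has nonempty interior. The exponent $2$ is optimal for every $d$.
\end{theorem}

Dropping the hypothesis on hyperplanes, we get the exact thresholds for any number of prescribed vertices that leaves at least two free.

\begin{corollary}\label{cor prescribed} (Prescribed vertices)
Let $2\le f\le d$, and let $B$ be any affinely independent $(d+1-f)$-tuple of points of $\R^d$. Then $V_d^B(E)$ has nonempty interior for every compact $E$ with
$$\hd(E)>d-1\quad\hbox{if } f\ge3,\qquad\qquad \hd(E)>d-\tfrac12\quad\hbox{if } f=2.$$
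Neither exponent can be lowered. In particular, the optimal form of \eqref{eqn GIT}, for all $d\ge2$, is $\hd(E)>\max(d-1,3/2)$.
\end{corollary}

Next we consider simplices of lower dimension. In contrast with $(d+k-1)/2$, our thresholds decrease as vertices are added.

\begin{theorem}\label{thm k} (Volumes of $k$-simplices)
Let $2\le k\le d$, and let $E\subset\R^d$ be a compact set not contained in a $(k-1)$-dimensional affine subspace.
\smallskip

(i) If $\hd(E)>(d-k+2)/2$, there is a base $B\in E^k$ for which $V_k^B(E)$ has positive Lebesgue measure.
\smallskip

(ii) If $\hd(E)>(d-k+3)/2$, then $V_k^B(E)$ has nonempty interior for some $B\in E^{k-1}$.
\smallskip

(iii) If $\hd(E)>(d-k+5)/2$, then $V_k^{x^0}(E)$ has nonempty interior for every $x^0\in\R^d$.
\end{theorem}

The hypothesis on $E$ is automatic when $\hd(E)>k-1$, while a cube of dimension $k-1$ has $V_k(E)=\{0\}$. Hence we have the following.

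\begin{corollary}\label{cor k}
If $(d+5)/3\le k\le d$, then $V_k(E)$ has nonempty interior for every compact $E\subset\R^d$ with $\hd(E)>k-1$. For positive measure, $k\ge(d+4)/3$ suffices. In both cases the exponent $k-1$ is optimal.
\end{corollary}

Finally, we record two direct analogues of Steinhaus' theorem. The second improves the exponent $d/2+1/4$ of \cite[Thm. 1.7]{GIT22}.

\begin{theorem}\label{thm diff} (Configurations of differences)
Let $d\ge2$ and let $E\subset\R^d$ be compact.
\smallskip

(i) If $\hd(E)>1$ and $E$ is not contained in a hyperplane, then the set $\{\det[x^1-y^1,\dots,x^d-y^d]: x^i,y^i\in E\}$ is a neighborhood of $0$.
\smallskip

(ii) If $\hd(E)>d/2$, then $\{(x-y)\cdot(z-w):x,y,z,w\in E\}$ is a neighborhood of $0$.
\smallskip

\noindent Both exponents are optimal.
\end{theorem}

The method is to spend vertices one at a time. Fixing an edge of a simplex amounts to projecting $E$ along that edge, which lowers the ambient dimension by one. We show that the edges can be chosen in $E$ so that Hausdorff dimension is essentially preserved. An $L^2$ estimate is applied only at the end, to one or two free vertices in a space of smaller dimension.

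The proofs are short because the deep input is already available. It is the radial projection theorem of Ren \cite{Ren}, which extends that of Orponen, Shmerkin and Wang \cite{OSW}. Theorem \ref{thm pinned} uses \cite{BOZ} in its place. Projecting along a spanned line is a familiar device in the discrete problem (cf. \cite{DT}), and radial projections and Beck-type theorems have been applied to volumes in \cite{SY,GP}.

We do not determine the optimal exponent in Theorem \ref{thm full}(ii), which lies between $1$ and $3/2$. Nor do we improve the Mattila--Sj\"olin exponent for distances.

\section{Reduction to fewer vertices}\label{sec reduction}

For $S\subset\R^n$, let $[S]\subset\PP^{n-1}$ be the set of lines through $0$ that contain a nonzero point of $S$. Polar coordinates show that
\begin{equation}\label{eqn polar}
\hd(S)-1\le\hd([S])\le\hd(S).
\end{equation}
Given linearly independent vectors $x^1,\dots,x^j$, we write $P$ for the orthogonal projection onto the orthogonal complement of their span. Then
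\begin{equation}\label{eqn factor}
\left|x^1\wedge\cdots\wedge x^j\wedge y^1\wedge\cdots\wedge y^l\right|
=\left|x^1\wedge\cdots\wedge x^j\right|\,\left|Py^1\wedge\cdots\wedge Py^l\right|.
\end{equation}
So, up to a nonzero factor, the volumes determined by $PS$ are volumes determined by $S$, provided that $x^1,\dots,x^j\in S$. These vectors will be selected using the following result.

\begin{theorem}\label{thm Ren} \cite{OSW,Ren}
Let $n\ge2$, and let $X\subset\R^n$ be a Borel set not contained in a hyperplane. Then
$$\sup_{x\in X}\,\hd([X-x])\ge\min(\hd(X),\,n-1).$$
\end{theorem}

This is \cite[Thm. 1.1]{Ren} with the pins taken from the set being projected. (If $\hd(X)>n-1$, apply it to a Borel subset of dimension $n-1$, together with $n+1$ affinely independent points of $X$.)

\begin{theorem}\label{thm reduction}
Let $S\subset\R^N$ be a compact set that spans $\R^N$ linearly, and let $0\le\sigma<\hd([S])$.
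\smallskip

(i) If $2\le n\le N$ and $\sigma<n-1$, there are linearly independent $x^1,\dots,x^{N-n}\in S$ with $\hd([PS])>\sigma$.
\smallskip

(ii) If $1\le n\le N-1$ and $\sigma<n$, there are linearly independent $x^1,\dots,x^{N-n}\in S$ with $\hd(PS)>\sigma$.
\smallskip

\noindent In both cases $PS$ lies in a space of dimension $n$.
\end{theorem}

\begin{proof}
(i) We use downward induction on $n$; for $n=N$ there is nothing to prove. Let $2\le n<N$ and $\sigma<n-1$. By the case $n+1$, there are $N-n-1$ vectors of $S$ whose projection $P$ satisfies $\hd([PS])>\sigma$. Identify the range of $P$ with $\R^{n+1}$. Since $PS$ spans this space, the $\sigma$-compact set $\Sigma=[PS]\subset\PP^n$ contains $n+1$ projectively independent points.

Cover $\PP^n$ by finitely many affine charts, each of which contains these $n+1$ points. In one of the charts, the part $X$ of $\Sigma$ lying in it has dimension greater than $\sigma$. This $X$ is not contained in a hyperplane. By Theorem \ref{thm Ren}, there is $p\in X$ such that the lines joining $p$ to the other points of $X$ form a set of dimension greater than $\sigma$.

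Write $p=[Px]$ with $x\in S$, and let $Q$ be the orthogonal projection of $\R^{n+1}$ along $Px$. The line joining $p$ to $[y]$ corresponds to $[Qy]$ under a projective isomorphism from the space of lines through $p$ onto $\PP^{n-1}$. Thus $\hd([QPS])>\sigma$. The map $QP$ is the projection associated with the previous vectors together with $x$, which completes the induction.
\smallskip

(ii) Apply (i) with $n+1$ in place of $n$. This gives $S'=PS\subset\R^{n+1}$ with $\hd([S'])>\sigma$. The last vector is chosen by Kaufman's argument \cite{K}.

Fix $\sigma<u<u'<\hd([S'])$. By Frostman's lemma, a compact subset of $[S']$ carries a probability measure $\nu$ with $\nu(B(e,r))\lesssim r^{u'}$. By \eqref{eqn polar}, $S'$ carries a probability measure $\mu$ of finite $u$-energy. For $e\in\PP^n$, let $Q_e$ be the orthogonal projection along $e$. Since $|Q_ev|=|v|\sin\angle(e,[v])$ and $u<u'$, we have $\int|Q_ev|^{-u}\,d\nu(e)\lesssim|v|^{-u}$. Therefore
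$$\int\!\!\iint|Q_e(y-z)|^{-u}\,d\mu(y)\,d\mu(z)\,d\nu(e)<\infty .$$
It follows that $\hd(Q_eS')\ge u>\sigma$ for some $e=[Px]$ with $x\in S$. Adjoin $x$ to the vectors already chosen.
\end{proof}

\section{Background material}\label{sec background}

We collect the remaining results that will be quoted. A general reference is \cite{Mat}.

\subsection{Projections onto lines}

For $A\subset\R^n$ and a unit vector $e$, write $e\cdot A=\{e\cdot x:x\in A\}$. The following estimates are due to Falconer \cite{F82} and to Peres and Schlag \cite{PS}; see \cite[Cor. 5.7]{Mat}.

\begin{theorem}\label{thm proj}
Let $n\ge2$ and let $A\subset\R^n$ be a Borel set.
\smallskip

(i) If $\hd(A)>1$, the set of $e$ for which $e\cdot A$ has measure zero has dimension at most $n-\hd(A)$.
\smallskip

(ii) If $\hd(A)>2$, the set of $e$ for which $e\cdot A$ has empty interior has dimension at most $n+1-\hd(A)$.
\end{theorem}

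In each case the exceptional set has dimension less than $n-1$.

\subsection{Spanned hyperplanes}

An affine hyperplane in $\R^n$ is \emph{spanned} by $X$ if it contains $n$ affinely independent points of $X$.

\begin{theorem}\label{thm Beck}
Let $n\ge2$, and let $X\subset\R^n$ be a Borel set with $\hd(X)>1$. The hyperplanes spanned by $X$ form a set of dimension $n$ in either of the following cases.
\smallskip

(i) $n=2$.
\smallskip

(ii) $\hd(X\setminus F)=\hd(X)$ for every finite union $F$ of hyperplanes.
\end{theorem}

Case (i) follows from Marstrand's slicing theorem \cite{Mar}, by which a set of lines of positive measure meets $X$ in infinitely many points. Case (ii) is contained in the main theorem of \cite{BOZ}, where a weaker nonconcentration hypothesis suffices.

\subsection{Two-point configurations}

The next statement is from \cite{GIT21}. It is also the case $k=2$, $p=1$ of \cite[Thm. 5.2]{GIT22}; condition \eqref{eqn PS} says that the canonical relations are local canonical graphs.

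\begin{theorem}\label{thm FIO}
Let $X^1,X^2\subset\R^n$ be open, and let $\Phi:X^1\times X^2\to\R$ be smooth, with
\begin{equation}\label{eqn PS}
\det\begin{pmatrix}0&d_y\Phi\\ (d_x\Phi)^T&\partial_x\partial_y\Phi\end{pmatrix}\ne0
\end{equation}
everywhere. If $E_i\subset X^i$ are compact and $\hd(E_1)+\hd(E_2)>n+1$, then $\Phi(E_1\times E_2)$ has nonempty interior.
\end{theorem}

\section{Proofs of theorems on full-dimensional simplices}\label{sec full}

The optimality assertions are proved in Sec. \ref{sec examples}.

\subsection{One free vertex}

\begin{proposition}\label{prop one}
Let $n\ge3$ and let $S\subset\R^n$ be compact. Suppose that the linear hyperplanes spanned by vectors of $S$ form a set of dimension $n-1$; this holds, in particular, if $n=3$ and $\hd([S])>1$. If $\hd(S)>1$, there are $y^1,\dots,y^{n-1}\in S$ such that
$$\left\{\left|\det\left[y^1,\dots,y^{n-1},x\right]\right|:x\in S\right\}$$
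has positive measure. If $\hd(S)>2$, they can be chosen so that this set has nonempty interior.
\end{proposition}

\begin{proof}
The claim for $n=3$ is Theorem \ref{thm Beck}(i), applied to $[S]$ in a suitable affine chart. By hypothesis, some spanned hyperplane has a unit normal $e$ outside the relevant exceptional set of Theorem \ref{thm proj}. If $y^1,\dots,y^{n-1}\in S$ span it, then the determinant equals $c\,e\cdot x$ with $c\ne0$. Taking absolute values preserves both positive measure and nonempty interior.
\end{proof}

\subsection{Two free vertices}

For unit vectors $\omega,\omega'\in\R^n$ at angle $\theta\in(0,\pi/2)$, set $\phi(\omega,\omega')=\log\sin\theta$. If $x=e^u\omega$ and $y=e^{u'}\omega'$, then
\begin{equation}\label{eqn logpolar}
\log|x\wedge y|=u+u'+\phi(\omega,\omega').
\end{equation}
Write $\omega=\cos\theta\,\omega'+\sin\theta\,\eta$, with $\eta$ a unit vector orthogonal to $\omega'$. The spherical gradient of $\phi$ in $\omega'$ is $-\cot\theta\,\eta$. For fixed $\omega'$, this is a local diffeomorphism in $\omega$. Hence, in local coordinates on the sphere,
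\begin{equation}\label{eqn Hess}
\det\partial_\omega\partial_{\omega'}\phi\ne0\qquad\hbox{for }0<\theta<\pi/2 .
\end{equation}

\begin{proposition}\label{prop two}
If $n\ge2$ and $S\subset\R^n$ is compact with $\hd(S)>(n+1)/2$, then $\{|x\wedge y|:x,y\in S\}$ has nonempty interior.
\end{proposition}

\begin{proof}
Let $\mu$ be a Frostman measure on $S$ with exponent $s>(n+1)/2$, and let $x_0\ne0$ be in its support. Since $s>1$, lines are $\mu$-null. So there are points $y_0$ of the support, arbitrarily near $x_0$, that are not on the line $\R x_0$. Fix one for which the angle between $x_0$ and $y_0$ lies in $(0,\pi/2)$.

Let $E_1,E_2$ be the intersections of $S$ with small closed balls about $x_0,y_0$. Each has dimension at least $s$. In the coordinates $(u,\omega)$ and $(u',\omega')$, the determinant \eqref{eqn PS} for the function \eqref{eqn logpolar} is
$$\det\begin{pmatrix}0&1&d_{\omega'}\phi\\ 1&0&0\\ (d_\omega\phi)^T&0&\partial_\omega\partial_{\omega'}\phi\end{pmatrix}
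=-\det\partial_\omega\partial_{\omega'}\phi .$$
This is nonzero by \eqref{eqn Hess}, and Theorem \ref{thm FIO} applies.
\end{proof}

\begin{remark}
For $n\ge3$, Proposition \ref{prop two} is contained in \cite{PP}. For $n=2$, the loss of rank discussed in \cite[Remark 4.1]{GIT22} occurs only where $x\wedge y=0$, and the localization above avoids it.
\end{remark}

\subsection{Proof of Theorem \ref{thm full}}

Let $S=E\times\{1\}\subset\R^{N}$, where $N=d+1$. Then $S$ spans $\R^N$ and $\hd([S])=\hd(E)$. Moreover, $V_d(x^0,\dots,x^d)$ is the absolute value of the determinant of the vectors $(x^i,1)$. In each step below, \eqref{eqn factor} transfers the conclusion from $PS$ back to $E$.

(i) Let $0\le\sigma<\min(\hd(E),1)$. Theorem \ref{thm reduction}(ii) with $n=1$ gives $d$ vectors for which $\hd(PS)>\sigma$. Hence $\hd(V_d(E))>\sigma$, proving the first assertion. If $\hd(E)>1$, apply Theorem \ref{thm reduction}(i) with $n=3$ and $\sigma=1$. We obtain $d-2$ vectors for which $PS\subset\R^3$ has $\hd(PS)\ge\hd([PS])>1$. Proposition \ref{prop one} supplies the other two vertices of the base.

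(ii) Theorem \ref{thm reduction}(ii) with $n=2$ and $\sigma=3/2$ gives $d-1$ vectors for which $PS\subset\R^2$ has dimension greater than $3/2$. Now apply Proposition \ref{prop two}.

(iii) Here necessarily $d\ge3$. Theorem \ref{thm reduction}(ii) with $n=3$ and $\sigma=2$ gives $d-2$ vectors for which $PS\subset\R^3$ has dimension greater than $2$. By \eqref{eqn polar}, $\hd([PS])>1$, so the last assertion of Proposition \ref{prop one} applies. \qed

\subsection{Proof of Theorem \ref{thm pinned}}

Translate so that $x^0=0$; then $E$ spans $\R^d$. Among the linear subspaces $W$ with $\hd(E\cap W)>2$, choose one of least dimension $n$. Note that $n\ge3$, and put $S=E\cap W$.

Let $\mu$ be a Frostman probability measure on $S$ with exponent $s>2$, supported in a small ball away from $0$. By the minimality of $W$, every proper subspace of $W$ meets $S$ in dimension at most $2$, and so is $\mu$-null. Project $\mu$ from the origin onto an affine hyperplane of $W$, identified with $\R^{n-1}$, and call the resulting measure $\nu$. It vanishes on all affine hyperplanes of $\R^{n-1}$. The preimage of a ball of radius $r$ meets the support of $\mu$ within $O(1/r)$ balls of radius $r$, so $\nu(B(y,r))\lesssim r^{s-1}$.

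Among the Borel subsets of $\operatorname{supp}\nu$ of full measure, choose one, $X$, of least Hausdorff dimension. The infimum is attained because this class is closed under countable intersections. We have $\hd(X)\ge s-1>1$. Removing finitely many hyperplanes from $X$ leaves a set of full measure, and hence does not change its dimension.

By Theorem \ref{thm Beck}(ii), the hyperplanes of $\R^{n-1}$ spanned by $X$ form a set of dimension $n-1$. Their cones are linear hyperplanes of $W$ spanned by vectors of $S$. Proposition \ref{prop one} now gives $x^1,\dots,x^{n-1}\in S$ such that the values $|x^1\wedge\cdots\wedge x^{n-1}\wedge x|$, $x\in S$, contain an interval.

Finally, choose $x^n,\dots,x^{d-1}\in E$ forming a basis of $\R^d/W$. For $x\in W$,
$$\left|\det\left[x^1,\dots,x^{d-1},x\right]\right|=c\,\left|x^1\wedge\cdots\wedge x^{n-1}\wedge x\right|,$$
with $c>0$ independent of $x$. \qed

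\subsection{Proof of Corollary \ref{cor prescribed}}

Take the first point of $B$ to be $0$, and let $P$ be the projection associated with the other $d-f$ points. By \eqref{eqn factor}, $V_d^B(E)$ is a positive multiple of $V_f^0(PE)$, where $PE\subset\R^f$ and $\hd(PE)\ge\hd(E)-(d-f)$.

If $f\ge3$, then $\hd(PE)>f-1\ge2$. Thus $PE$ is not contained in a hyperplane, and Theorem \ref{thm pinned} applies. If $f=2$, then $\hd(PE)>3/2$, and Proposition \ref{prop two} applies. \qed

\subsection{Proof of Theorem \ref{thm diff}}

(i) Let $(x^0,\dots,x^{d-1})$ be the base given by Theorem \ref{thm full}(i). The linear functional
$$\ell(x)=\det\left[x^1-x^0,\dots,x^{d-1}-x^0,\,x\right]$$
maps $E$ onto a set of positive measure. By Steinhaus' theorem, $\ell(E-E)$ is a neighborhood of $0$.

(ii) We may assume that the affine span of $E$ is $\R^n$, where $2\le n\le d$. Since $\hd(E)>d/2\ge\max(n/2,1)$, we have
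$$n-\hd(E)<\min(\hd(E),\,n-1).$$
By Theorem \ref{thm Ren}, there is $w\in E$ with $\hd([E-w])>n-\hd(E)$. By Theorem \ref{thm proj}(i), there is then $z\in E$ such that $(z-w)\cdot E$ has positive measure. Apply Steinhaus' theorem again. \qed

\section{Volumes of $k$-simplices, general $k$}\label{sec k}

We need a version of Proposition \ref{prop two} with only one free vertex. It is a variant on the sphere of the pinned distance estimate of \cite{PS}, allowing an arbitrary radial weight.

\begin{proposition}\label{prop sphere}
If $n\ge3$ and $S\subset\R^n$ is compact with $\hd([S])>n/2$, then there is $y\in S$ such that $\{|x\wedge y|:x\in S\}$ has positive measure.
\end{proposition}

\begin{proof}
Removing a small open ball about the origin, we may assume that $0\notin S$. Let $\Omega=\{x/|x|:x\in S\}$. For $\omega\in\Omega$, let $r(\omega)$ be the least $r>0$ with $r\omega\in S$; this is a Borel function. Let $\nu$ be a Frostman measure on $\Omega$ with exponent $\sigma>n/2$, and put $m=n-1\ge\sigma$.

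As $\nu$ has no atoms, its support contains two points at an angle in $(0,\pi/2)$. By \eqref{eqn Hess}, they have coordinate neighborhoods $U,U'$ such that
\begin{equation}\label{eqn gradient}
\left|\nabla_{\omega'}\big(\phi(\omega_1,\omega')-\phi(\omega_2,\omega')\big)\right|\gtrsim|\omega_1-\omega_2|
\end{equation}
for $\omega_1,\omega_2\in U$ and for $\omega'$ in a neighborhood $U''$ of $\overline{U'}$. All the $\omega'$-derivatives of this difference are $O(|\omega_1-\omega_2|)$.

Let $\lambda_{\omega'}$ be the image of $\nu|_U$ under $\omega\mapsto\log r(\omega)+\phi(\omega,\omega')$. For large $\tau>0$, set
$$F(\omega')=\widehat{\lambda_{\omega'}}(\tau)=\int_Ue^{-i\tau\phi(\omega,\omega')}\,r(\omega)^{-i\tau}\,d\nu(\omega).$$
Fix $\chi\in C_0^\infty(U'')$ with $\chi\ge0$ and $\chi=1$ near $\overline{U'}$. Apply Sobolev's inequality on cubes of side $1/\tau$, each of which has $\nu$-measure $O(\tau^{-\sigma})$. This gives
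$$\int_{U'}|F|^2\,d\nu\lesssim\tau^{m-\sigma}\sum_{|\alpha|\le m}\int\chi\,\big|\tau^{-|\alpha|}\partial^\alpha F\big|^2\,d\omega'.$$
Each $\tau^{-|\alpha|}\partial^\alpha F$ is an integral of the same form as $F$, with an additional amplitude whose derivatives are bounded uniformly in $\tau$. Expand the square and integrate by parts in $\omega'$, using \eqref{eqn gradient}. Each integral in the sum is then bounded by a constant times
$$\iint(1+\tau|\omega_1-\omega_2|)^{-m-1}\,d\nu(\omega_1)\,d\nu(\omega_2)\lesssim\tau^{-\sigma}.$$
Since $m-2\sigma<-1$, it follows that
$$\int_{U'}\int_\R\big|\widehat{\lambda_{\omega'}}(\tau)\big|^2\,d\tau\,d\nu(\omega')<\infty .$$
Hence, for some $\omega'\in U'\cap\Omega$, the nonzero measure $\lambda_{\omega'}$ has an $L^2$ density. By \eqref{eqn logpolar}, it is carried by $\{\log|x\wedge\omega'|:x\in S,\ x\wedge\omega'\ne0\}$. Take $y=r(\omega')\omega'$.
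\end{proof}

\begin{proof}[Proof of Theorem \ref{thm k}]
The thresholds increase with $d$. In (i) and (ii) we may therefore replace $\R^d$ by the affine span of $E$, and in (iii) by the affine span of $E\cup\{x^0\}$. Either span has dimension at least $k$. Put $n=d-k+2$, so that $2\le n\le d$ and $d-n=k-2$.
\smallskip

(i) If $k=d$, this is Theorem \ref{thm full}(i). Otherwise $n\ge3$, and $\sigma=n/2$ is less than both $\hd(E)$ and $n-1\le d-1$. By Theorem \ref{thm Ren}, there is $x^0\in E$ such that $S=E-x^0$ satisfies $\hd([S])>\sigma$. Theorem \ref{thm reduction}(i) gives $k-2$ vectors of $S$ for which $PS\subset\R^n$ has $\hd([PS])>n/2$. Proposition \ref{prop sphere} supplies the last vertex of the base, and \eqref{eqn factor} finishes the proof.
\smallskip

(ii) If $k=2$, then $n=d$, and we apply Proposition \ref{prop two} to $E-x^0$ for any $x^0\in E$. If $k\ge3$, then $\sigma=(n+1)/2$ is less than both $\hd(E)$ and $n\le d-1$. Choose $x^0\in E$ by Theorem \ref{thm Ren}, so that $S=E-x^0$ satisfies $\hd([S])>\sigma$. Theorem \ref{thm reduction}(ii) gives $k-2$ vectors of $S$ for which $PS\subset\R^n$ has dimension greater than $(n+1)/2$. Now apply Proposition \ref{prop two} and \eqref{eqn factor}.
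\smallskip

(iii) The set $S=E-x^0$ spans $\R^d$, and \eqref{eqn polar} gives $\hd([S])\ge\hd(E)-1>(n+1)/2$. The rest of the proof of (ii) applies unchanged.
\end{proof}

\section{Optimality of the exponents}\label{sec examples}

\subsection{Lattice examples}\label{subsec lattice}

For $0<s<d$ and a rapidly increasing sequence of integers $q_j$, the set
$$E=\bigcap_j\left\{x\in[0,1]^d:\operatorname{dist}\big(x,q_j^{-1}\Z^d\big)\le q_j^{-d/s}\right\}$$
has dimension $s$ (Falconer \cite{F85}). It contains $\{0,1\}^d$,, so it is not contained in a hyperplane.

Let $\Phi$ be a homogeneous polynomial of degree $D$, with integer coefficients, in the coordinates of finitely many points. Its values on points of $E$ are covered by $O(q_j^D)$ intervals of length $O(q_j^{-d/s})$. They therefore form a set of dimension at most $Ds/d$.

Taking $D=d$ shows that Theorems \ref{thm full}(i) and \ref{thm diff}(i) are optimal. Taking $D=2$ does the same for Theorem \ref{thm diff}(ii). Taking $\Phi=V_k^2$ shows that no exponent below $d/(2k)$ is possible in Theorem \ref{thm k}.

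\subsection{Besicovitch sets}

We use a standard example (see \cite{Mat}). There is a null set in $\R^2$ containing a line in every direction. The union of its rational translates is also null, so its complement contains a compact set $K$ of positive area. Every affine function on $\R^2$ maps $K$ onto a nowhere dense set.

Regard $K$ as a subset of $\R^2\times\{0\}\subset\R^d$, and let $E=K\cup\{e_3,\dots,e_d\}$. Then $\hd(E)=2$, and $E$ is not contained in a hyperplane. For any base $B$ in $\R^d$, the volume is the absolute value of an affine function of the remaining vertex, so $V_d^B(E)$ is nowhere dense. Thus Theorems \ref{thm full}(iii) and \ref{thm pinned} are optimal.

\subsection{Rational points with varying denominators}

The lattice examples do not reach the exponent $3/2$ needed for Corollary \ref{cor prescribed}. For this we let the denominator vary, as in Jarn\'ik's work on simultaneous approximation \cite{J}.

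\begin{proposition}\label{prop rational}
Let $d\ge2$ and $0<s<(d+1)/2$. There is a compact $K\subset\R^d$ with $\hd(K)\ge s$ such that $\{Q(x,y):x,y\in K\}$ is nowhere dense for every bilinear form $Q$ with integer coefficients.
\end{proposition}

\begin{proof}
Fix $s<s_1<(d+1)/2$ and put $\beta=(d+1)/s_1>2$. For large $q$, let $R_q$ be the set of points $a/p$, where $p\in[q,2q]$ is prime and $a\in\{1,\dots,p-1\}^d$. Set $N_q=q^{d+1}/\log q$.

Points of $R_q$ with different denominators have first coordinates at least $1/(4q^2)$ apart. Together with the prime number theorem, this gives
\begin{equation}\label{eqn count}
\#\big(R_q\cap B(x,2dr)\big)\lesssim
\begin{cases} r^dN_q,& r\ge1/q,\\ 1+q^2r,& r<1/q.\end{cases}
\end{equation}
In the second case, each prime contributes $O(1)$ points. Also, any fixed cube of side $\ell$ in $[0,1]^d$ has at least $c\,\ell^dN_q$ points of $R_q$ in its middle half once $q$ is large, where $c>0$ depends only on $d$.

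We build $K$ in generations, starting from $[0,1]^d$ with side $\ell_0=1$ and mass $1$. Having built generation $j-1$, choose $q=q_j$ very large and put $\ell_j=q^{-\beta}$. Generation $j$ consists of the closed cubes of side $\ell_j$, centered at points of $R_q$, that lie inside a cube of generation $j-1$. They are disjoint because $\beta>2$. Divide the mass of each old cube equally among the new cubes inside it. Let $K$ be the limit set and $\mu$ the limit measure.

Suppose that the cubes of generation $j-1$ have mass at most $\ell_{j-1}^s$. Then those of generation $j$ have mass
$$m_j\lesssim\ell_{j-1}^{s-d}/N_q=\ell_{j-1}^{s-d}\,(\log q)\,\ell_j^{s_1},$$
which is at most $\ell_j^s$ for large $q$. So this bound holds in every generation.

Now let $\ell_j\le r\le\ell_{j-1}$. If $r\ge1/q$, then \eqref{eqn count} gives
$$\mu(B(x,r))\lesssim\ell_{j-1}^{s-d}\,r^d\le r^s.$$
If $r<1/q$, observe that $q^{-d-1}(1+q^2r)\le2r^{s_1}$. Indeed, for $r\le q^{-2}$ the left side is at most $2\ell_j^{s_1}$, and for $r>q^{-2}$ it is at most $2rq^{1-d}\le2r^{(d+1)/2}$. Hence
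$$\mu(B(x,r))\lesssim\ell_{j-1}^{s-d}\,(\log q)\,r^{s_1}\le r^s$$
for large $q$. By the mass distribution principle, $\hd(K)\ge s$.

Finally, for $x,y\in K$ and each $j$, the number $Q(x,y)$ is within $O(q_j^{-\beta})$ of a fraction with denominator at most $4q_j^2$. Let $t$ be a rational number with denominator $v$. Such a fraction is either equal to $t$ or at distance at least $1/(4vq_j^2)$ from it. Since $\beta>2$, the number $t+1/(8vq_j^2)$ is not a value of $Q$ on $K\times K$ when $j$ is large. The set of values is compact and has dense complement, so it is nowhere dense.
\end{proof}

To see that Corollary \ref{cor prescribed} is optimal, choose coordinates in which the first point of $B$ is $0$ and the others span $\{0\}\times\R^{d-f}$. Let $E=K\times[0,1]^{d-f}$ with $K\subset\R^f$. Then $V_d^B(E)$ is a multiple of $V_f^0(K)$. For $f\ge3$, let $K$ be an $(f-1)$-dimensional cube in a hyperplane through $0$. For $f=2$, use Proposition \ref{prop rational} with $Q(x,y)=\det[x,y]$ and $s$ close to $3/2$.

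\section{Final comments}\label{sec comments}

Three of the examples in \cite{GIT22} now have an answer to the question of sharpness. The exponent for strongly pinned volumes can be lowered to exactly $d-1$. For $d\ge2$, the exponent for dot products of differences can be lowered to exactly $d/2$. On the other hand, Proposition \ref{prop rational} shows that the exponent $(d+1)/2$ in the case $l=1$ of \cite[Thm. 1.8]{GIT22} cannot be lowered.

For sets not contained in a hyperplane, two problems remain. The threshold for $V_d(E)$ to have nonempty interior lies in $[1,3/2]$. With one prescribed vertex and all the others free, it lies in $[3/2,2]$. The upper bound here is Theorem \ref{thm pinned} (Proposition \ref{prop two} if $d=2$), and the lower bound comes from adjoining $e_3,\dots,e_d$ to the planar set of Proposition \ref{prop rational}. That example also shows that the last step in the proof of Theorem \ref{thm full}(ii) loses nothing in general. An improvement would have to use more information about $PS$ than its dimension.

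For $k$ small compared with $d$, there is a wide gap between Theorem \ref{thm k} and the lower bound $d/(2k)$ of Sec. \ref{subsec lattice}. Our reduction gains half a dimension for each vertex that is fixed. It would be interesting to know whether, for sets containing a nondegenerate $k$-simplex, the true threshold is $O(d/k)$.

\end{document}
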